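\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\hmin}{h_{\min}}
\newcommand{\hmax}{h_{\max}}

\begin{document}
\begin{frontmatter}

\title{Deviation inequalities and cutoff for the exclusion process in a ballistic random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider asymmetric exclusion processes on a segment of length $N$ with site-dependent rates. By a martingale method, we prove a Bernstein type inequality for the time needed to approach the ground state. No homogeneity and no hydrodynamic limit is required. As an application, the exclusion process at positive density has total variation cutoff in almost every uniformly elliptic i.i.d.\ ballistic environment, with or without traps. Its mixing time is $N^{1+1/(2\lambda)+o(1)}$, where $\lambda$ is the trapping exponent, as predicted by Lacoin and Yang. We also obtain cutoff for every uniformly biased deterministic environment, and for the associated card shuffles.
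\end{abstract}

\begin{keyword}
Deviation inequalities; martingales; exclusion process; random environment; mixing time; cutoff
\MSC primary 60K35; 60K37; 60J27; secondary 60G42; 60E15
\end{keyword}

\end{frontmatter}

\section{Introduction}

The asymmetric exclusion process on a segment is a basic model of driven transport. For constant rates, its convergence to equilibrium is well understood. The mixing time is linear in the length $N$ of the segment \cite{BBHM}, the distance to equilibrium falls abruptly from $1$ to $0$ \cite{LL}, and the profile of this cutoff is known \cite{BN}. The last two results use the hydrodynamic limit or the exact solvability of the homogeneous model.

Less is known when the rates vary in space. For one particle, cutoff is understood, see \cite{DLP} for birth and death chains and \cite{GK} for random environments. For a positive density of particles in an i.i.d.\ ballistic environment, Schmid \cite{S} proved that the mixing time is of order $N$ if the local drift is bounded away from zero, and of larger order otherwise. Lacoin and Yang \cite{LY} treated all transient environments. For $N^{\beta+o(1)}$ particles they obtained a polynomial upper bound and the lower bound
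\begin{equation}\label{LYbound}
N^{\max\{1,\,1/\lambda,\,\beta+1/(2\lambda)\}+o(1)},
\end{equation}
where $\lambda$ is defined in Example 2 below. They conjectured that \eqref{LYbound} is sharp. These works leave open whether there is cutoff. To our knowledge, this was unknown even for a drift bounded away from zero. We prove cutoff at positive density in the whole ballistic regime $\lambda>1$, and we prove the upper bound matching \eqref{LYbound} for $\beta=1$ and all $\lambda>0$, see Theorem \ref{main}.

Our starting point is the martingale method of Dedecker and Fan \cite{DF}, as extended to non-homogeneous chains by Fan, Alquier and Doukhan \cite{FAD}. These authors show that the conditional expectation of a functional is a Lipschitz function of the present state. This controls the differences of the Doob martingale, and gives concentration around a mean that never has to be computed. The last feature is essential here, since no formula for the mixing time is available. In \cite{FAD} the Lipschitz property comes from a one-step contraction. We replace contraction by a delay: a slightly perturbed configuration catches up with the original one, in the stochastic order, after a short extra time. The functional we study is a hitting time; see \cite{BHP} for the general relation between hitting times and cutoff.

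The Lipschitz property is proved in Section \ref{secLip}. Section \ref{secDev} contains the Bernstein type inequality and its consequence in total variation. Moments of the hitting time are estimated in Section \ref{secMom}. Section \ref{secApp} applies these bounds to deterministic environments, to random environments and to card shuffling.

\subsection{Notations}

The sites are $1,\dots,N$, and the bond $x\in\{1,\dots,N-1\}$ joins the sites $x$ and $x+1$. A \emph{path} is an integer-valued function on an interval of $\mathbb{Z}$ with increments in $\{0,1\}$. A configuration of $k$ particles, $1\le k\le N-1$, is identified with the path
\[
h(x)=\text{number of particles in }\{1,\dots,x\},\qquad 0\le x\le N.
\]
We extend it by $h(x)=0$ for $x\le0$ and $h(x)=k+x-N$ for $x\ge N$. The set $\Omega$ of these paths is ordered pointwise and is stable under maxima. On $[0,N]$, its extreme elements are
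\[
\hmin(x)=(x-N+k)^+\qquad\text{and}\qquad \hmax(x)=\min\{x,k\}.
\]
For an integer $D\ge0$, define $L_D:\Omega\to\Omega$ by
\[
L_Dh(x)=\max\{h(x-D),\ h(x+D)-D\}.
\]
The inequality $L_Dh\le g$ means that, in passing from $h$ to $g$, no particle moves more than $D$ sites to the right and no hole moves more than $D$ sites to the left. The map $L_D$ is increasing, commutes with maxima, and decreases with $D$. Moreover,
\begin{equation}\label{triangle}
L_{D+D'}h\le L_DL_{D'}h .
\end{equation}

For an irreducible finite Markov chain, let $d(t)$ be the total variation distance to equilibrium at time $t$, maximised over the initial state. Put $\tmix(\varepsilon)=\inf\{t:d(t)\le\varepsilon\}$. A sequence of chains has \emph{cutoff} if $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for all $\varepsilon\in(0,1)$.

\subsection{A class of exclusion processes}\label{secmodel}

Each bond $x$ carries a right Poisson clock of rate $p_x$ and a left Poisson clock of rate $q_x$. All clocks are independent. When one rings, a particle crosses the bond in that direction if the exclusion rule allows it. We shall also use a \emph{floor} $f\in\Omega$, below which the path cannot go. The updates are then
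\begin{equation}\label{update}
\begin{array}{ll}
\text{right clock:}& h(x)\leftarrow\max\{f(x),\,h(x-1),\,h(x+1)-1\},\\[2pt]
\text{left clock:}& h(x)\leftarrow\min\{h(x-1)+1,\,h(x+1)\}.
\end{array}
\end{equation}
This defines a chain $X^f$ on $\{h\in\Omega:h\ge f\}$, which is reversible for
\[
\pi^f(h)\ \propto\ \exp\Big\{-\sum_x b_xh(x)\Big\},\qquad b_x=\ln(p_x/q_x).
\]
The exclusion process is $X=X^{\hmin}$, with equilibrium $\pi=\pi^{\hmin}$. A subscript in $\PP_g$ or $\EE_g$ denotes the initial state.

For an interval $I$ of bonds, put $b(I)=\sum_{x\in I}b_x$. An interval with $b(I)<0$ is a \emph{trap} of depth $-b(I)$. Let
\[
H(l,r)=\max\{-b(I):\ I\subset\{l+1,\dots,r-1\}\},\qquad H=H(0,N),
\]
where the empty interval is allowed. We assume that, for constants $\alpha\in(0,1)$ and $\kappa>0$, and an integer $w\in[(\ln N)^2,N]$,
\begin{equation}\label{hyp}
\alpha\le p_x,q_x\le1,\qquad H\le\kappa\ln N,\qquad b(I)\ge(\ln N)^2\ \text{ if }|I|\ge w .
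\end{equation}
In particular, every trap has fewer than $w$ bonds.

Fix integers $0=c_0<c_1<\dots<c_J=N$, called \emph{cuts}, such that
\begin{equation}\label{cuts}
c_j-c_{j-1}\le20w\ \text{ for all }j,\qquad c_j-c_{j-1}\ge10w\ \text{ for }1<j<J .
\end{equation}
The sites $c_{j-1}+1,\dots,c_j$ form a \emph{cell}. Denote
\[
H'=\max_{1\le j\le J}H(c_{j-1},c_j),\qquad S=\sum_{j=1}^{J-1}e^{H(c_{j-1},c_{j+1})},
\]
and
\begin{equation}\label{Delta}
\Theta(D)=De^{H'}+\min\{S,De^H\},\qquad s=w^8e^H,\qquad \Delta=w^{21}\,\Theta(e^H).
\end{equation}
Note that $\Theta(aD)\le a\Theta(D)$ for $a\ge1$, and that $s\le\Delta\le2w^{21}e^{2H}$ for any choice of cuts. The powers of $w$ are not optimised.

In Sections \ref{secLip}--\ref{secMom}, we assume \eqref{hyp} and $N\ge N_0(\alpha,\kappa)$. Constants $C$ depend only on $\alpha$ and $\kappa$. A quantity is \emph{negligible} if it is at most $N^Ce^{-(\ln N)^2}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. This property is preserved by intersections of $N^C$ events.

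\subsection{Examples}

\textbf{Example 1.} Let the rates be arbitrary in $[\alpha,1]$, subject to $b_x\ge\eta$ for some $\eta\in(0,1]$. Then \eqref{hyp} holds for large $N$, with $w=\lceil\eta^{-1}(\ln N)^2\rceil$ and $H=0$. This includes slow bonds and periodic rates. The environment may depend on $N$ and need not have a scaling limit.

\textbf{Example 2.} The model of \cite{S,LY} is $p_x=\omega_x$ and $q_x=1-\omega_{x+1}$, where $(\omega_x)_{x\ge1}$ are i.i.d.\ with values in $[\alpha,1-\alpha]$. We write $\mathbf{P}$ and $\mathbf{E}$ for their law and its expectation. Put $\rho_x=(1-\omega_x)/\omega_x$ and assume that $\mathbf{E}\ln\rho_1<0$. If $\mathbf{P}(\rho_1>1)>0$, let $\lambda$ be the positive root of
\[
\mathbf{E}\,\rho_1^{\lambda}=1.
\]
Otherwise let $\lambda=\infty$. The environment is \emph{ballistic}, that is, a single particle has positive speed, if and only if $\mathbf{E}\rho_1<1$, see \cite{So}. This is equivalent to $\lambda>1$. Condition \eqref{hyp} is checked in Subsection \ref{secRE}.

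\section{Lipschitz property of the remaining time}\label{secLip}

Define
\[
G=\{h\in\Omega:L_wh\le\hmin\},\qquad \tau=\inf\{t\ge0:X_t\in G\},\qquad T(g)=\EE_g\tau .
\]
The aim of this section is to show that a local change of $g$ changes $T(g)$ by at most $\Delta$.

The maps \eqref{update} are increasing in $h$ and $f$. This gives the following \emph{comparison principle}. Suppose that two processes use the same clocks at the bonds strictly between $l$ and $r$. If their floors and initial states are ordered on $[l,r]$, and their values at $l$ and $r$ are ordered up to time $t$, then they are ordered on $[l,r]$ up to time $t$. Since $G$ is a decreasing set, it follows that $T$ is increasing.

We shall use two known theorems.
\begin{description}
\item[\textbf{[A]}] (Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}.) Give positive weights to the elements of a matroid of rank $m$, and give each basis a probability proportional to the product of its weights. Consider the chain that removes a uniformly chosen element from the current basis, and then completes it to a basis by an element chosen proportionally to its weight. Its spectral gap is at least $1/m$.
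\item[\textbf{[B]}] (Peres and Winkler \cite{PW}.) Start the single-site heat-bath dynamics of a monotone system from its greatest state. If updates are suppressed according to a deterministic schedule, then the law at any given time becomes stochastically larger.
\end{description}
Theorem [B] applies here, because the two clocks at $x$ amount to a heat-bath update of $h(x)$ at rate $p_x+q_x$.

\subsection{Local systems}

Let $0\le l<r\le N$, let $f$ be a path on $[l,r]$, and let $A\ge f(l)$ and $B\ge f(r)$ be integers with $0\le B-A\le r-l$. The corresponding \emph{local system} is the dynamics \eqref{update} at the bonds strictly between $l$ and $r$, on the paths $h\ge f$ with $h(l)=A$ and $h(r)=B$. Its least state is
\begin{equation}\label{fplus}
f^+(x)=\max\{f(x),\,A,\,B-r+x\},
\end{equation}
and its greatest state is $\min\{A+x-l,B\}$. Its equilibrium is again proportional to $\exp\{-\sum b_xh(x)\}$. If there is no floor, we call the system \emph{free}.

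\begin{lem}\label{local}
\begin{enumerate}
\item Under the equilibrium of a local system, w.o.p.\ any $w$ consecutive integers of $[l,r]$ contain a point where $h=f^+$.
\item For any $g\in\Omega$, we have $L_wh\le g$ w.o.p.\ under $\pi^g$. If $f\le g$ and $X_0^f=g$, then w.o.p.\ $L_wX_t^f\le g$ for all $t\le N^C$.
\item If $r-l\le100w$, then the law of a local system at time $w^8e^{H(l,r)}$ is at negligible distance from equilibrium, for any initial state.
\end{enumerate}
\end{lem}

\begin{rem}
In point 3, it is important that $e^{H(l,r)}$ appears to the power one. The proof uses that the paths above a floor are the bases of a matroid \cite{BMN}. Exchange walks on these matroids were studied in \cite{CTY}.
\end{rem}

\noindent\emph{Proof.}
Let $\nu$ be the equilibrium of the local system. If $I$ is a maximal interval on which $h>f^+$, then $h-\mathbf{1}_I$ is also a state, and $\nu(h)=e^{-b(I)}\nu(h-\mathbf{1}_I)$. So a given $I$ is such an interval with probability at most $e^{-b(I)}$. Summing over the intervals with $|I|\ge w$ proves point 1.

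Suppose that $h$ and $g$ agree at some $x\in[z-w,z]$ and some $y\in[z,z+w]$. Then
\[
h(z-w)\le g(x)\le g(z),\qquad h(z+w)-w\le g(y)-(y-z)\le g(z).
\]
By point 1, the set $E=\{h:L_wh\not\le g\}$ therefore has negligible $\pi^g$-probability. The process $X^f$ started from $g$ lies below a stationary version of $X^g$. The latter jumps at rate at most $2N$, so it visits $E$ before time $t$ with probability at most $(1+2Nt)\pi^g(E)$. This proves point 2.

For point 3, put $n=r-l$ and identify a state with its set $U$ of occupied sites. Then $\nu(U)\propto\prod_{u\in U}\gamma_u$, where $\gamma_u=\exp\{b_1+\dots+b_{u-1}\}$. These weights satisfy
\begin{equation}\label{weights}
\gamma_{u}\ge\alpha\gamma_{u+1},\qquad \gamma_u\le e^{H(l,r)}\gamma_v\quad\text{for }l<u\le v\le r .
\end{equation}
The constraint $h\ge f^+$ says that, for each $i$, the $i$th particle of $h$ is not to the right of the $i$th particle of $f^+$. Thus the states are the transversals of a nested family of intervals, and they are the bases of a matroid. Write $U-x+y$ for $(U\setminus\{x\})\cup\{y\}$. By [A], for any function $\varphi$,
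\begin{equation}\label{DU}
\mathrm{Var}_\nu(\varphi)\le\sum_{U,\ x<y}\frac{\nu(U)\gamma_y}{Z(U,x)}\big(\varphi(U)-\varphi(U-x+y)\big)^2 .
\end{equation}
The sum is over $x\in U$ and $y\notin U$ such that $U-x+y$ is a state. Here $Z(U,x)$ is the sum of $\gamma_u$ over all $u$ such that $U-x+u$ is a state.

Fix a term of \eqref{DU}. Let $x=y_1<\dots<y_j$ be the particles of $U$ in $[x,y)$, and put $y_{j+1}=y$. We join $U$ to $U-x+y$ by moving the particle at $y_i$ to $y_{i+1}$, one step at a time, for $i=j,j-1,\dots,1$. This takes at most $n$ jumps. All of them lower the path, so the floor is respected. Let $W$ be the state just before the jump from $v$ to $v+1$, where $y_i\le v<y_{i+1}$. Then
\[
\frac{\nu(U)\gamma_y}{Z(U,x)\,\nu(W)}=\frac{\gamma_{y_i}}{\gamma_v}\cdot\frac{\gamma_{y_{i+1}}}{Z(U,x)} .
\]
We bound this ratio using \eqref{weights}. If $y_{i+1}=y_i+1$, the first factor is $1$, and the second is at most $\gamma_{y_{i+1}}/\gamma_y\le e^{H(l,r)}$. Otherwise $u=y_{i+1}-1$ is a hole of $U$ between $x$ and $y$, so $U-x+u$ is a state. The second factor is then at most $1/\alpha$, and the first is at most $e^{H(l,r)}$.

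The state $U$ is determined by $(W,v)$ and the four sites $x,y,y_i,y_{i+1}$. By the Cauchy--Schwarz inequality and $p_v\ge\alpha$, we get
\[
\mathrm{Var}_\nu(\varphi)\le\alpha^{-2}n^5e^{H(l,r)}\sum_{W,v}\nu(W)\,p_v\big(\varphi(W)-\varphi(W-v+(v+1))\big)^2 ,
\]
where the sum is over the allowed right jumps. This sum is the Dirichlet form of the local system. Hence its spectral gap is at least $\alpha^2n^{-5}e^{-H(l,r)}$. The distance to equilibrium at time $t$ is at most $(\min\nu)^{-1/2}e^{-t\,\mathrm{gap}}$, and $\min\nu\ge2^{-n}\alpha^{n^2}$. Since $n\le100w$ and $w\ge(\ln N)^2$, point 3 follows.
\hfill\qed

\subsection{Relaxation above a floor}

We first treat a free system. Censoring in short windows was already used for this model in \cite{LY}. In the schedule below, a trap that straddles a cut has to be equilibrated only three times, however many particles cross it.

\begin{lem}\label{descent}
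Let $l<r$ be cuts, let $z\in[l,r]$ be an integer, and put $v(x)=(x-z)^+$. Let $Y$ be the free local system on $[l,r]$ with boundary values $0$ and $r-z$, started from its greatest state. For any $t\ge w^{11}\Theta(r-l)$, w.o.p.
\[
Y_t(x)=v(x)\qquad\text{for all }x\in[l,r]\text{ with }|x-z|\ge30w .
\]
\end{lem}

\noindent\emph{Proof.}
The least state is $v$, so the event is decreasing. By [B], it suffices to prove the claim for one deterministic censoring schedule.

Let $c\in(l,r)$ be a cut, with neighbouring cuts $c^-<c<c^+$. For the current state $Y$, put
\[
A=Y(c^-),\qquad B=Y(c^+)-(c^+-c).
\]
The cell to the left of $c$ contains $n_1=Y(c)-A$ particles, and the cell to the right contains $n_2=Y(c)-B$ holes. We define two operations at $c$. Both use only the bonds strictly between $c^-$ and $c^+$, so they preserve $A$ and $B$. In a free system, the path is above the least state at every bond with a particle somewhere to its left and a hole somewhere to its right. By point 1 of Lemma \ref{local}, in equilibrium w.o.p.
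\begin{equation}\label{inversion}
\text{no hole lies $w$ or more sites to the right of a particle.}
\end{equation}

The \emph{slow operation} runs the union of the two cells for a time $w^8e^{H(c^-,c^+)}$. By point 3 of Lemma \ref{local} and \eqref{inversion}, w.o.p.\ it ends with $n_1n_2=0$ or $n_1+n_2\le w$. Thus
\begin{equation}\label{slow}
Y(c)\le\max\{A,\,B,\,(A+B+w)/2\}.
\end{equation}

The \emph{fast operation} repeats the following step $w^2$ times: run the two cells separately for a time $w^8e^{H'}$, then run only the bond $c$ for a unit of time. Its duration is at most $2w^{10}e^{H'}$. The number $Z=\min\{n_1,n_2\}$ is at most $20w$, and changes by at most one in each step. Suppose that $Z>w$ at the start of a step. By \eqref{inversion}, w.o.p.\ the site $c$ is occupied and the site $c+1$ is empty when the bond is opened. Then $Z$ cannot increase, and it decreases with probability at least $(1-e^{-p_c})e^{-q_c}\ge\alpha/6$. A binomial variable with parameters $w^2$ and $\alpha/6$ exceeds $20w$ w.o.p. Hence w.o.p.\ $Z$ reaches $[0,w+1]$ and stays there, and the operation ends with
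\begin{equation}\label{fast}
Y(c)\le\max\{A,B\}+w+1 .
\end{equation}

Consider the property
\[
(P_a):\qquad Y(c)\le v(c)+\big(a-|c-z|/2\big)^+\quad\text{at every cut }c\in[l,r].
\]
Put $n=r-l$, and let $a_0$ be the least multiple of $w$ with $a_0\ge2n+4w$. Then $(P_{a_0})$ holds initially. We perform one round for each of the values $a=a_0,a_0-w,\dots,4w$. In round $a$, the treatment of a cut $c\in(l,r)$ depends on $\theta=a-|c-z|/2$. We do nothing if $\theta\le0$, apply the slow operation if $0<\theta<3w$, and apply the fast operation if $\theta\ge3w$. The cuts of odd index are treated simultaneously, and then those of even index. All other updates are suppressed.

We claim that round $a$ turns $(P_a)$ into $(P_{a-w})$, provided that \eqref{slow} and \eqref{fast} hold for its operations. The function $v(x)+a-|x-z|/2$ is affine with slope $1/2$. A neighbour of $c$ is either an endpoint of $[l,r]$, where $Y=v$, or at distance at least $10w$ from $c$. So the bounds $(P_a)$ at $c^-$ and $c^+$ give
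\begin{align}
A&\le\max\{v(c^-),\ v(c)+\theta-5w\},\label{Abound}\\
B&\le\max\{v(c^+)-(c^+-c),\ v(c)+\theta-5w\}.\label{Bbound}
\end{align}
In particular, $\max\{A,B\}\le v(c)+(\theta-5w)^+$. There are three cases.
\begin{itemize}
\item If $\theta\le0$, then $Y(c)=v(c)$ before and after the round.
\item If $\theta\ge3w$, then \eqref{fast} gives $Y(c)-v(c)\le(\theta-5w)^++w+1\le\theta-w$.
\item If $0<\theta<3w$, then $\max\{A,B\}\le v(c)$, and $|c-z|>2w$ because $a\ge4w$. For $c<z$, we have
\[
v(c^+)-(c^+-c)=v(c)-\min\{c^+-c,\,z-c\}\le v(c)-2w,
\]
since $c^+-c\ge10w$ or $c^+=r\ge z$. Thus $B\le v(c)-2w$ by \eqref{Bbound}. For $c>z$, the same argument with \eqref{Abound} gives $A\le v(c)-2w$. In both cases, \eqref{slow} yields $Y(c)=v(c)$.
\end{itemize}
This proves the claim. Hence w.o.p.\ $(P_{3w})$ holds after the last round, that is, $Y=v$ at all cuts with $|c-z|\ge6w$. If $Y(c)=v(c)$ and $c\le z$, then $Y=v$ on $[l,c]$. Likewise, if $Y(c)=v(c)$ and $c\ge z$, then $Y=v$ on $[c,r]$. Since cells have length at most $20w$, the required event holds.

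There are at most $3n$ rounds, and each cut undergoes at most three slow operations. The total duration is therefore at most
\[
12nw^{10}e^{H'}+3w^8\min\{S,ne^H\}\le w^{11}\Theta(n).
\]
We suppress all further updates up to time $t$.
\hfill\qed

\medskip
We now pass to an arbitrary floor $f\in\Omega$. Denote
\[
K(f)=\{g\in\Omega:\ L_{30w}\,g\le f\le g\},\qquad t_D=w^{12}\Theta(D)+s .
\]
The comparison of a floor with a wedge, used in point 2 below, appears for constant rates in \cite{CMT}.

\begin{lem}\label{floor}
\begin{enumerate}
\item W.o.p.\ the processes $X^f$ started from all the states of $K(f)$ coincide at time $s$. Their laws at time $s$ are at negligible distance from $\pi^f$.
\item Let $w\le D\le N^C$ and $L_Dg\le f\le g$. Then the law of $X^f_{t_D}$ started from $g$ is at negligible distance from $\pi^f$.
\end{enumerate}
\end{lem}

\noindent\emph{Proof.}
Let $\bar g$ be the greatest element of $\Omega$ with $L_{31w}\bar g\le f$. Apply point 2 of Lemma \ref{local} to the greatest element of $K(f)$, and use \eqref{triangle}. We find that w.o.p.\ all the processes started in $K(f)$ stay between $f$ and $\bar g$ up to time $s$.

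Fix a bond $x$, and put $[l,r]=[x-32w,x+32w]\cap[0,N]$. Let $Y^-$ and $Y^+$ be the local systems on $[l,r]$ with floor $f$, started from $f$ and $\bar g$ respectively. Let $\nu^-$ and $\nu^+$ be their equilibria. On the above event, they enclose all our processes on $[l,r]$. Since $Y^-\le Y^+$, point 3 of Lemma \ref{local} gives
\begin{equation}\label{disagree}
\PP\big(Y^+_s(x)\ne Y^-_s(x)\big)\le\nu^+[h(x)]-\nu^-[h(x)]+\text{negligible}.
\end{equation}

Let $y\in[l,r]$ with $|y-x|\le w$. Either $l=0$ or $l\le y-31w$, and in both cases $\bar g(l)\le f(y)$. In the same way, $\bar g(r)-r+y\le f(y)$. By \eqref{fplus}, the least state of $Y^+$ equals $f$ at $y$. So, by point 1 of Lemma \ref{local}, a sample of $\nu^+$ w.o.p.\ touches $f$ both in $[l,x]$ and in $[x,r]$. Condition on its leftmost and rightmost contact points $l'\le x\le r'$. Between them, it is distributed as the equilibrium with floor $f$ and boundary values $f(l')$ and $f(r')$. By the comparison principle, this law is stochastically below the restriction of $\nu^-$. Therefore the right-hand side of \eqref{disagree} is negligible, and a union bound over $x$ proves coalescence. A sample of $\pi^f$ lies in $K(f)$ w.o.p., which gives the rest of point 1.

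For point 2, put $t=w^{12}\Theta(D)$. It suffices to show that $X_t^f\in K(f)$ w.o.p. By point 2 of Lemma \ref{local} and \eqref{triangle}, w.o.p.
\begin{equation}\label{stay}
L_{D+w}X^f_u\le f\qquad\text{for all }u\le t .
\end{equation}
Fix $z\in[0,N]$. Let $l$ be the last cut with $l\le z-D-w$, or $l=0$ if there is none. Let $r$ be the first cut with $r\ge z+D+w$, or $r=N$ if there is none. Then $r-l\le44D$. On the event \eqref{stay}, we have for all $u\le t$,
\begin{equation}\label{bdry}
X_u^f(l)\le f(z),\qquad X^f_u(r)\le f(z)+r-z .
\end{equation}
Also $f(x)\le f(z)+(x-z)^+$ for all $x$. The comparison principle gives $X^f_t\le f(z)+Y_t$ on $[l,r]$, with $Y$ as in Lemma \ref{descent}. Since $t\ge w^{11}\Theta(r-l)$, we obtain w.o.p.
\[
X_t^f(z-30w)\le f(z),\qquad X_t^f(z+30w)\le f(z)+30w .
\]
If $z\pm30w$ falls outside $[l,r]$, the corresponding inequality follows directly from \eqref{bdry}. A union bound over $z$ shows that $L_{30w}X^f_t\le f$ w.o.p.
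\hfill\qed

\subsection{The Lipschitz bound}

\begin{lem}\label{lip}
\begin{enumerate}
\item The distance $d(t_N)$ is negligible, and $T(\hmax)\le2t_N\le N^C$.
\item If $g,g'\in\Omega$ and $L_wg'\le g$, then $T(g')\le T(g)+\Delta$.
\item If $g$ and $g'$ differ by one jump, then $|T(g')-T(g)|\le\Delta$.
\end{enumerate}
\end{lem}

\begin{rem}
This lemma plays the role of Lemma 2.1 in \cite{FAD}. We compare both $g$ and $g'$ with the equilibrium above a common floor. The floor is so low that the process started from $g$ does not feel it before time $s$.
\end{rem}

\noindent\emph{Proof.}
Every $g\in\Omega$ satisfies $L_Ng=\hmin$, so $d(t_N)$ is negligible by Lemma \ref{floor}. Moreover, $1-\pi(G)$ is negligible by Lemma \ref{local}. Hence $\PP_g(\tau>t_N)\le1/2$ for all $g$, and the Markov property gives point 1. In particular, $\max T$ times a negligible quantity is at most $1$. Together with point 1 of Lemma \ref{floor}, this yields
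\begin{equation}\label{Tsmall}
T\le s+1\qquad\text{on }K(\hmin).
\end{equation}

For point 2, we may replace $g'$ by $\max\{g,g'\}$. Put $m=\lceil8s\rceil$ and $f=L_mg$. Then $L_{m+w}g'\le f\le g'$. Let $t=t_{m+w}$. Since $T$ is increasing and $X\le X^f$, Lemma \ref{floor} gives
\begin{equation}\label{up}
T(g')\le t+\EE_{g'}T(X_t)\le t+\EE_{g'}T(X_t^f)\le t+\pi^f[T]+1 .
\end{equation}

Now start from $g$. Each particle jumps to the right at rate at most $1$, and each hole jumps to the left at rate at most $1$. A Poisson variable of mean $s$ exceeds $m$ with probability at most $e^{-m}$. So w.o.p.\ $X_u\ge f$ for all $u\le s$. On this event $X$ coincides with $X^f$ up to time $s$, and hence lies above the process $X^f$ started from $f$. By point 1 of Lemma \ref{floor},
\begin{equation}\label{low}
\EE_gT(X_s)\ge\pi^f[T]-1 .
\end{equation}
On the other hand, $\EE_g[T(X_s);\tau>s]=\EE_g(\tau-s)^+\le T(g)$. On $\{\tau\le s\}$, point 2 of Lemma \ref{local}, applied at time $\tau$, shows that $L_{2w}X_s\le\hmin$ up to a negligible probability. By \eqref{Tsmall}, we deduce that
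\begin{equation}\label{back}
\EE_gT(X_s)\le T(g)+s+2 .
\end{equation}
Combining \eqref{up}--\eqref{back} and using $m+w\le10w^8e^H$, we get
\[
T(g')-T(g)\le10w^{20}\Theta(e^H)+2s+4\le\Delta .
\]

Finally, if $g$ and $g'$ differ by one jump, then $L_1g'\le g$ and $L_1g\le g'$. So point 3 follows from point 2.
\hfill\qed

\section{Deviation inequalities for $\tau$}\label{secDev}

\subsection{Bernstein type bound}

\begin{prop}\label{bern}
For any $g\in\Omega$ and any $x>0$,
\begin{equation}\label{bernineq}
\PP_g\big(|\tau-T(g)|\ge x\big)\le3\exp\Big\{-\frac{x^2}{160\,\Delta\,(T(g)+x)}\Big\}.
\end{equation}
\end{prop}

The process may make of order $N$ jumps per unit of time, so a bound on the effect of one jump is not enough. We also use that $T(X_t)$ can hardly increase. A martingale with small jumps that cannot rise quickly cannot fall quickly either.

\medskip
\noindent\emph{Proof.}
Let $(\mathcal{F}_t)$ be the natural filtration. The Doob martingale of $\tau$ is
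\[
M_t=\EE_g[\tau\,|\,\mathcal{F}_t]=t\wedge\tau+T(X_{t\wedge\tau}).
\]
By point 3 of Lemma \ref{lip}, its jumps are bounded by $\Delta$. Put $\sigma_0=0$ and
\[
\sigma_{j+1}=(\sigma_j+\Delta)\wedge\inf\{t\ge\sigma_j:\ |M_t-M_{\sigma_j}|\ge3\Delta\},\qquad \xi_j=M_{\sigma_{j+1}}-M_{\sigma_j}.
\]
The $\xi_j$ are martingale differences, and $|\xi_j|\le4\Delta$.

Let $E_j=\{\xi_j>2\Delta\}$ and $F_j=\{\sigma_{j+1}<\sigma_j+\Delta\}$. By point 2 of Lemma \ref{local} and point 2 of Lemma \ref{lip}, given $\mathcal{F}_{\sigma_j}$, w.o.p.
\[
T(X_t)\le T(X_{\sigma_j})+\Delta\qquad\text{for all }t\in[\sigma_j,\sigma_j+\Delta].
\]
So $\PP(E_j|\mathcal{F}_{\sigma_j})$ is negligible, and in particular at most $1/14$. On $F_j\setminus E_j$, we have $\xi_j\le-3\Delta$. Therefore
\[
\xi_j\le2\Delta-5\Delta\mathbf{1}_{F_j}+7\Delta\mathbf{1}_{E_j}.
\]
Taking conditional expectations gives $\PP(F_j|\mathcal{F}_{\sigma_j})\le1/2$. Two applications of the Azuma--Hoeffding inequality now yield, for any $n\ge1$,
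\[
\PP_g(\sigma_n<n\Delta/4)\le e^{-n/8},\qquad
\PP_g\big(|M_{\sigma_n}-T(g)|\ge x\big)\le2\exp\Big\{-\frac{x^2}{32n\Delta^2}\Big\}.
\]
Take $n=\lceil4(T(g)+x)/\Delta\rceil$, and suppose that $\sigma_n\ge n\Delta/4$. If $\tau\le\sigma_n$, then $M_{\sigma_n}=\tau$. Otherwise $M_{\sigma_n}\ge\sigma_n\ge T(g)+x$. In both cases, $|\tau-T(g)|\ge x$ implies $|M_{\sigma_n}-T(g)|\ge x$. For $x\ge\Delta$, we have $n\le5(T(g)+x)/\Delta$, and \eqref{bernineq} follows. For $x<\Delta$, its right-hand side exceeds $1$.
\hfill\qed

\subsection{Total variation bound}

From now on, we write $T_*=T(\hmax)$.

\begin{prop}\label{tv}
For any $\varepsilon\in(0,1)$, there is a constant $C_\varepsilon$ such that, for $N\ge N_0(\alpha,\kappa,\varepsilon)$ and all $k$,
\[
|\tmix(\varepsilon)-T_*|\le C_\varepsilon\big(\sqrt{\Delta T_*}+\Delta\big).
\]
In particular, there is cutoff whenever $\Delta=o(T_*)$.
\end{prop}

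\noindent\emph{Proof.}
Run the processes from all initial states with the same clocks. When the one started from $\hmax$ enters $G$, all of them are in $G\subset K(\hmin)$. By point 1 of Lemma \ref{floor},
\begin{equation}\label{coal}
\PP(\text{they do not all coincide at time }t+s)\le\PP_{\hmax}(\tau>t)+\text{negligible}.
\end{equation}
The left-hand side is an upper bound for $d(t+s)$. Conversely,
\[
d(t)\ge\pi(G)-\PP_{\hmax}(X_t\in G)\ge\PP_{\hmax}(\tau>t)-\text{negligible}.
\]
Since $s\le\Delta$, the result follows from Proposition \ref{bern}.
\hfill\qed

\section{Moment inequalities}\label{secMom}

To apply Proposition \ref{tv}, we need lower bounds for $T_*$.

\begin{prop}\label{mom}
\begin{description}
\item[\textbf{[i]}] For any $g\in\Omega$, we have $\mathrm{Var}_g(\tau)\le C\Delta\,(T(g)+\Delta)$.
\item[\textbf{[ii]}] We have $N/2-w\le T_*\le2t_N\le w^{13}\big(Ne^{H'}+S+e^H\big)$.
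\item[\textbf{[iii]}] Let $1<x<y<N$, and suppose that the bonds $x,\dots,y-1$ form a trap of depth $H_0$. Then
\[
T_*\ge\tfrac18\,F\,e^{H_0/2},\qquad\text{where}\quad F=\min\{x-1,\,N-x+1,\,k,\,N-k\}-2w .
\]
\end{description}
\end{prop}

The mechanism behind [iii] is that a half-filled trap limits the current to about $e^{-H_0/2}$. It is due to Lacoin and Yang \cite{LY}. We include a proof of the form we need.

\medskip
\noindent\emph{Proof.}
Point [i] follows by integrating \eqref{bernineq}. The upper bounds in [ii] follow from Lemma \ref{lip} and \eqref{Delta}. To go from $\hmax$ to $G$, the leftmost particle must make at least $N-k-w$ right jumps, and the rightmost hole at least $k-w$ left jumps. Each of these two kinds of jump occurs at rate at most $1$, which gives the lower bound in [ii].

For [iii], we may assume that $F>0$. Occupy the sites $u=x,\dots,y$ independently, with odds $\gamma_u/\sqrt{\gamma_x\gamma_y}$. This law is stationary for the free dynamics on $[x-1,y]$. Let $Y$ be the resulting stationary height process, normalised by $Y(y)=\hmax(x-1)$. Then $Y_0\le\hmax$ on $[x-1,y]$, and $Y(x-1)\ge\hmax(x-1)-w$.

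Let $R_t$ count the rings before time $t$ of two kinds: those of the right clock at $x-1$ while the site $x$ is empty in $Y$, and those of the right clock at $y$ while the site $y$ is occupied in $Y$. These two clocks are independent of $Y$, and $\gamma_x/\gamma_y=e^{H_0}$. Hence $\EE R_t\le2te^{-H_0/2}$.

We claim that the process started from $\hmax$ satisfies $X_t\ge Y_t-R_t$ on $[x-1,y]$. Interior updates preserve this inequality, and so do left rings at the endpoints and the rings counted by $R$. After an uncounted right ring at $x-1$,
\[
X(x-1)\ge X(x)-1\ge Y(x)-1-R=Y(x-1)-R .
\]
After an uncounted right ring at $y$, we have $X(y)\ge X(y-1)\ge Y(y-1)-R=Y(y)-R$. This proves the claim.

Every $h\in G$ satisfies $h\le\hmin+w$. Therefore
\[
R_\tau\ge\hmax(x-1)-\hmin(x-1)-2w=F .
\]
By Markov's inequality, $\PP_{\hmax}(\tau\le t)\le2te^{-H_0/2}/F$. The choice $t=Fe^{H_0/2}/4$ gives [iii].
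\hfill\qed

\section{Applications}\label{secApp}

\subsection{Uniformly biased environments}

\begin{prop}\label{det}
In Example 1, with $\alpha$ and $\eta$ fixed, the exclusion process has cutoff for any sequence of environments and any sequence $1\le k_N\le N-1$. More precisely, for any $\varepsilon\in(0,1)$,
\[
\tmix(\varepsilon)=T_*+O\big(\sqrt N(\ln N)^{34}\big),\qquad T_*\ge(1/2-o(1))N .
\]
\end{prop}

The power $\sqrt N$ cannot be lowered in this generality, as the case of one particle with constant rates shows.

\medskip
\noindent\emph{Proof.}
Here $H=H'=0$, $S\le N$ and $w=O((\ln N)^2)$. Thus $\Delta\le2w^{21}$, and $N/2-w\le T_*\le3w^{13}N$ by Proposition \ref{mom}. It remains to apply Proposition \ref{tv}.
\hfill\qed

\subsection{Random environments}\label{secRE}

The following theorem is the main result of the paper. We use the convention $1/\infty=0$.

\begin{thm}\label{main}
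In Example 2, the following statements hold for $\mathbf{P}$-almost every environment and all $\varepsilon\in(0,1)$.
\begin{description}
\item[\textbf{[i]}] Assume that the environment is ballistic, and that $k_N/N$ is bounded away from $0$ and $1$. Then the exclusion process has cutoff, and
\[
\tmix(\varepsilon)=N^{1+1/(2\lambda)+o(1)} .
\]
\item[\textbf{[ii]}] If $\lambda>2$, then there is cutoff for any sequence $1\le k_N\le N-1$.
\item[\textbf{[iii]}] For any $\lambda>0$ and any sequence $1\le k_N\le N-1$,
\[
\tmix(\varepsilon)\le N^{\max\{1+1/(2\lambda),\,1/\lambda\}+o(1)} .
\]
\end{description}
\end{thm}

The exponent in [iii] is that of \eqref{LYbound} with $\beta=1$. The theorem does not decide cutoff for $\lambda\le1$, nor for vanishing densities when $1<\lambda\le2$. It also does not settle the conjecture of \cite{LY} for general $\beta<1$.

\medskip
\noindent\emph{Proof.}
Take $w=\lceil(\ln N)^3\rceil$, and put $V(I)=\sum_{x\in I}\ln\rho_x$. By telescoping,
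\begin{equation}\label{tele}
|b(I)+V(I)|\le\ln(1/\alpha).
\end{equation}
The variables $\ln\rho_x$ are bounded and have negative mean. By Hoeffding's inequality, the last condition in \eqref{hyp} fails with probability at most $N^2e^{-cw}$ for large $N$, where $c>0$. So it holds almost surely for all large $N$.

We shall prove that almost surely, for a suitable choice of cuts,
\begin{equation}\label{env}
e^H\le N^{1/\lambda+o(1)},\qquad e^{H'}\le N^{1/(2\lambda)+o(1)},\qquad S\le N^{\max\{1,1/\lambda\}+o(1)},
\end{equation}
and that, under the density assumption of [i],
\begin{equation}\label{Tlow}
T_*\ge N^{1+1/(2\lambda)-o(1)} .
\end{equation}
If $\lambda=\infty$, then $p_x\ge1/2\ge q_x$ and $H=0$. Thus \eqref{env} is immediate, and \eqref{Tlow} follows from point [ii] of Proposition \ref{mom}. Assume now that $\lambda<\infty$.

Let $\mathcal{I}_N$ be the set of pairs $(I,I')$ of disjoint, possibly empty, intervals of bonds whose union has diameter at most $20w$. Put
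\[
Q_N=\sum_{(I,I')\in\mathcal{I}_N}e^{\lambda(V(I)+V(I'))},\qquad
2H_*=\max_{(I,I')\in\mathcal{I}_N}\big(-b(I)-b(I')\big).
\]
Each term of $Q_N$ has mean $1$, so $\mathbf{E}Q_N=O(Nw^4)$. Also $Q_N$ increases with $N$. Markov's inequality and the Borel--Cantelli lemma along the powers of $2$ give $Q_N\le N^{1+o(1)}$ almost surely. Traps have fewer than $w$ bonds, so by \eqref{tele},
\[
e^H\le e^{2H_*}\le N^{1/\lambda+o(1)} .
\]
In particular, \eqref{hyp} holds for large $N$.

Call a trap \emph{deep} if its depth exceeds $H_*$. By the definition of $H_*$, the union of two disjoint deep traps has diameter larger than $20w$. So two deep traps that meet a third one must meet each other. The deep traps thus fall into classes of pairwise intersecting intervals. The intervals of a class have a common bond, and we choose one such bond as a cut. The cuts of different classes are more than $18w$ apart. Any length of at least $10w$ can be divided into lengths in $[10w,20w]$, so we can add further cuts to obtain \eqref{cuts}. Every deep trap now contains a cut, whence $H'\le H_*$.

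A nonempty interval of bonds lies in at most two of the intervals $(c_{j-1},c_{j+1})$. By \eqref{tele},
\[
\sum_{j=1}^{J-1}e^{\lambda H(c_{j-1},c_{j+1})}\le N+2\alpha^{-\lambda}Q_N\le N^{1+o(1)} .
\]
If $\lambda\ge1$, then $S$ is at most this sum. If $\lambda<1$, then $S$ is at most its power $1/\lambda$. This proves \eqref{env}.

For \eqref{Tlow}, we use the classical exponential tilting. Tilt the law of each $\omega_x$ by the density $\rho_x^\lambda$. Under the new law, $\ln\rho_x$ has mean $\mu=\mathbf{E}[\rho_1^\lambda\ln\rho_1]>0$. Fix $\delta\in(0,1)$, and let $n=\lfloor(1-\delta)\ln N/(\lambda\mu)\rfloor$. By the law of large numbers under the tilted law, for $|I|=n$ and $N$ large,
\[
\mathbf{P}\big(V(I)\ge(1-\delta)\mu n\big)\ge\tfrac12e^{-\lambda(1+\delta)\mu n}\ge\tfrac12N^{-1+\delta^2}.
\]
The interval $[N/3,2N/3]$ contains at least $N/(4n)$ disjoint intervals of length $n$. The probability that none of them satisfies this event is summable in $N$. Letting $\delta\to0$ along a sequence, we see that almost surely $[N/3,2N/3]$ contains a trap of depth at least $(1/\lambda-o(1))\ln N$. Point [iii] of Proposition \ref{mom} then gives \eqref{Tlow}.

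We can now conclude. By Lemma \ref{lip}, $\tmix(\varepsilon)\le t_N$ for large $N$, so \eqref{env} gives [iii]. For $\lambda>1$, \eqref{Delta} and \eqref{env} give
\begin{equation}\label{Deltaiid}
\Delta\le N^{3/(2\lambda)+o(1)}+N^{\min\{1,\,2/\lambda\}+o(1)} .
\end{equation}
Since $\lambda>1$, both exponents are strictly smaller than $1+1/(2\lambda)$. Thus [i] follows from \eqref{Tlow}, Proposition \ref{tv} and [iii]. If $\lambda>2$, both exponents are smaller than $1$, while $T_*\ge N/2-w$ for all $k$. This proves [ii].
\hfill\qed

\subsection{Biased card shuffling}

Place cards labelled $1,\dots,N$ on the sites. When the right clock at $x$ rings, put the cards at $x$ and $x+1$ in increasing order. When the left clock rings, put them in decreasing order. This chain is irreducible, but it is in general not reversible when the bias varies. For constant rates, its cutoff was proved in \cite{LL}.

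\begin{prop}
The card shuffle has cutoff in Example 1, and in almost every ballistic environment of Example 2.
\end{prop}

\noindent\emph{Proof.}
For each $k$, the positions of the $k$ largest labels form the exclusion process with $k$ particles. These $N-1$ projections determine the permutation. Let $\overline T$ be the maximum of $T_*$ over $k$. The number $\Delta$ does not depend on $k$. By the proof of Proposition \ref{det}, or by \eqref{Tlow} and \eqref{Deltaiid}, we have $\Delta\le N^{-c}\,\overline T$ for some $c>0$ and all large $N$.

Projections do not increase the total variation distance. So Proposition \ref{tv} gives $\tmix(\varepsilon)\ge(1-o(1))\overline T$ for the shuffle. For the upper bound, fix $\delta>0$ and sum \eqref{coal} over $k$. By Proposition \ref{bern},
\[
d\big((1+\delta)\overline T+s\big)\le3N\exp\Big\{-\frac{\delta^2\,\overline T}{160(1+\delta)\Delta}\Big\}+\text{negligible}.
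\]
The right-hand side tends to $0$, and $s\le\Delta=o(\overline T)$. This completes the proof.
\hfill\qed

\end{document}
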